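\documentclass[12pt]{article}
\usepackage{amsthm,amsmath,amssymb}
\title{A Smooth Rational Surface of Degree 14\\ in Projective Fourspace}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newcommand{\C}{{\mathbb C}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\sX}{{\mathcal X}}
\newcommand{\sE}{{\mathcal E}}
\newcommand{\sK}{{\mathcal K}}
\newcommand{\HH}{{\rm H}}
\newcommand{\h}{{\rm h}}
\newcommand{\eps}{\varepsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\maketitle

\begin{abstract}
We construct a smooth rational surface of degree $14$ and sectional genus $17$ in complex projective fourspace. In particular, the degree of such surfaces is not bounded by $12$. The surface is obtained by smoothing an explicit union of two planes, two quadrics and a scroll.
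\end{abstract}

\section{Introduction}

Smooth rational surfaces in $\P^4$ have bounded degree. This was conjectured by Hartshorne and Lichtenbaum and proved by Ellingsrud and Peskine~\cite{ep}. Decker and Schreyer~\cite{ds} obtained the bound $52$. The largest examples in the literature have degree $12$: they are the five families of sectional genus $13$ due to Abo, Ranestad and Schreyer~\cite{ar,as}. It has been believed that $12$ is the true bound (see the introduction of~\cite{voica}), and Ellia~\cite{ellia} proved this for surfaces ruled in cubics or quartics.

We show that \emph{there is a smooth rational surface in $\P^4$ over $\C$ with degree $14$ and sectional genus $17$} (Theorem~\ref{main}). We do not determine the exact bound, nor whether degree $13$ occurs. Remark~\ref{last} explains why the next step beyond $14$ is of a different nature.

The surfaces of degree $12$ were found by a computer search among Beilinson monads. Our construction is a degeneration, and it can be checked by hand. It has two ingredients.

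\vspace{1mm}
(1) We fix a plane $P$ and attach to it a rational octic scroll along a plane quartic. Each hyperplane through $P$ contains four rulings. These are disjoint except in three hyperplanes, where we add a plane and two quadrics. The union is a Cohen--Macaulay surface $X_0$ of degree $14$ with an involution. We study its deformations through the sheaf $T^1$, as in Friedman~\cite{friedman}. Most of its special points are the $R_3$- and $E_3$-points of Calabri, Ciliberto, Flamini and Miranda~\cite{ccfm}.

\vspace{1mm}
(2) Six double lines of $X_0$ cannot be smoothed to first order. We arrange that certain singular points of $X_0$ collide, and these lines are then smoothed to second or third order. This choice was suggested by the smoothings of rational singularities studied by Wahl~\cite{wahl} and by de Jong and van Straten~\cite{dv}, although their results are not used. The collisions impose five equations in five unknowns. In the spirit of Schreyer~\cite{schreyer}, we solve them over a finite field and lift the solution.

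\section{Deformations of reducible surfaces}

\subsection{Smoothing parameters}\label{sec:gen}

A Cohen--Macaulay surface $X$ in a smooth fourfold is locally defined by the maximal minors of a $k\times(k+1)$ matrix. Its local embedded deformations are exactly those obtained by perturbing the entries (\cite{schaps}, \cite[\S8]{hart}). So there are no local obstructions, and global obstructions are the classes in $\HH^1N_X$ given by differences of local liftings. Suppose that $X$ is projective and invariant under a finite group $G$. Then the fixed locus of $G$ in the Hilbert scheme has tangent space $(\HH^0N_X)^G$. It is cut out in this space by a map to $(\HH^1N_X)^G$, whose quadratic part is the obstruction to extending a deformation to second order (see \cite[\S\S6,\,11]{hart}).

Let two components $F,F'$ cross normally along a curve $L$. A deformation with parameter $\tau$ is locally $xy=\mu(z,\tau)$. The first nonzero coefficient of $\mu$, as a series in $\tau$, is a section of $T^1=N_{L/F}\otimes N_{L/F'}$. We call it the \emph{leading section} along $L$.

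We often use the matrix
\begin{equation}\label{matrix}
\begin{pmatrix}\eta_1&0&v_1\\0&\eta_2&v_2\end{pmatrix}.
\end{equation}
If its four nonzero entries are local coordinates, its minors define an \emph{$R_3$-point}. This consists of the \emph{middle component} $F=\{\eta_1=\eta_2=0\}$ and two transversal sheets $S_i=\{\eta_i=v_i=0\}$. After row and column operations and a change of coordinates, any deformation merely replaces the zeros in the first and second rows by series $a(v_2,\tau)$ and $b(v_1,\tau)$. Along $F\cap S_1$ it reads $\eta_2v_1=av_2$. Hence $T^1$ is the direct sum of the sheaves $N_{L/F}\otimes N_{L/S_i}(-\text{point})$ on the two double curves, with coefficients $a$ and $b$. If $a$ and $b$ are units times powers of $\tau$, the generic fiber is smooth. Indeed, after dividing the first two columns by these units, it has coordinates $\eta_1,v_2$.

For a family $\sX$ given by a perturbation of (\ref{matrix}), let $\widehat\sX\subset\sX\times\P^1$ be the scheme of linear relations between the two rows. It is isomorphic to $\sX$ wherever the matrix is nonzero. Over an $R_3$-point, its special fiber is obtained by blowing up the middle component, and $\widehat\sX$ is smooth over the base at a general point of the exceptional curve.

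\subsection{A local model}

\begin{lemma}\label{morse}
Consider the family
\begin{equation}\label{model}
xy=w\,g(x,y,z,w),\qquad \tau=zw,
\end{equation}
where $g(x,y,0,w)=g_0(x,y)$ and $g_0(0,0)=0$. After changing $x$ and $y$, it becomes $xy=\mu(z,w)=\sum_{j\ge1}\mu_j(z)w^j$. The leading section along the $z$-axis is $\mu_j(z)/z^j$ for the least $j$ with $\mu_j\ne0$. Moreover,
\[
\mu_1(0)=0,\qquad \mu_2(0)=\partial_xg_0(0)\,\partial_yg_0(0).
\]
If the curve $g_0=0$ is smooth and has contact of order exactly $2$ with one of the axes, then $\mu_2(0)=0$ and $\mu_3(0)\neq0$.
\end{lemma}

\begin{proof}
By the Morse lemma with parameters, $-\mu$ is the critical value of $xy-wg$ as a function of $x,y$. For $z\ne0$ we substitute $w=\tau/z$. If $g_0=c_1x+c_2y+\cdots$, the critical value at $z=0$ is $-c_1c_2w^2+\cdots$. If $c_2=0$ and $y^2$ has coefficient $c$ in $g_0$, it is $-cc_1^2w^3+\cdots$.
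\end{proof}

\section{Construction}

The construction has four steps:
\begin{itemize}
\item[(1)] Write down the reducible surface $X_0$.
\item[(2)] Determine its invariant first order deformations.
\item[(3)] Show that one of them extends to a smoothing.
\item[(4)] Show that the smooth surface is rational.
\end{itemize}

\subsection{The reducible surface}

For parameters $\alpha,\beta,\eps,\lambda$, we define polynomials in $u$:
\begin{gather*}
p=u^2-1,\qquad n=u^2+\alpha-\beta,\qquad e=\eps\bigl((\beta-1)u^2-\alpha\bigr),\\
s=u(n+e),\qquad t=u^2n+e,\qquad f=un-e,\qquad q=t+\lambda u^2p,\\
R=un+e+\lambda u(u-1)(u+\beta)+\lambda(1+\lambda)u^2(u+1),\\
\Sigma_0=tn^2-t^2+s^2 .
\end{gather*}
We also put $\varphi=u^2+t/(\lambda p)$. Note the identities
\begin{equation}\label{ident}
t\mp s=(u\mp1)(un\mp e),\qquad un+e/\eps=(u-1)(u^2+\beta u+\alpha).
\end{equation}
Let $r$ be a nonzero root of $s$, regarded locally as a function of the parameters, and set
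\[
E_1=\lambda(1+\eps)+2\eps,\quad E_2=R(r),\quad E_3=(\alpha-\beta)^2+\eps\alpha,\quad E_4=R(-1).
\]

\begin{lemma}\label{param}
There is a complex point of the parameter space at which $E_1,\dots,E_4$ vanish and form local coordinates, and at which the following hold.
\begin{itemize}
\item[\rm(a)] The numbers $\alpha,\beta,\eps,\lambda,1+\eps,1+\lambda,\beta^2\pm4\alpha,n(1)$ are nonzero. The polynomials $n,e$ are coprime, and $s$ is a cubic with distinct roots.
\item[\rm(b)] $R$ is a cubic with roots $-1,r,r'$. The numbers $\pm1,r,r'$ and the three roots of $f$ are all distinct.
\item[\rm(c)] The quartic $q$ has distinct roots, and $q(r)q(r')s(r')\ne0$.
\item[\rm(d)] $\varphi(r)\neq0$ and $\varphi(r)\neq\varphi(0)$.
\item[\rm(e)] $\Sigma_0/u^2$ is a quartic with distinct roots. None of them is $0$, $r$, $r'$ or a root of $q$.
\end{itemize}
\end{lemma}

\begin{proof}
The verification is carried out in the Appendix.
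\end{proof}

We fix such a point. Then $f(u)$ and $f(-u)$ are coprime, and so are $s$ and $t$ by (\ref{ident}). We regard $s$ and $t$ as binary quartics, so that $s$ has the roots $0,\infty,\pm r$.

Let $P\subset\P^4$ be the plane $x_3=x_4=0$. Let $\rho:\widetilde\P\to\P^4$ be its blow-up, with exceptional divisor $E$. The function $\theta=x_3/x_4$ makes $\widetilde\P$ a $\P^3$-bundle over $\P^1$. We map $S=\P^1\times\P^1$, with coordinates $u$ and $(b:\zeta)$, to $\widetilde\P$ by
\begin{equation}\label{scroll}
x_0=\lambda p\,(ub+\zeta),\quad x_1=sb,\quad x_2=tb+ux_0,\quad x_3=s\zeta,\quad x_4=t\zeta .
\end{equation}
The ruling $L_u$ lies in the fiber $\theta=s(u)/t(u)$. It meets $P$ at
\[
\gamma(u)=(\lambda up:s:q).
\]
Let $G$ be the group generated by the involution that changes the signs of $x_0,x_1,x_3$. It acts on $S$ by changing the signs of $u$ and $\zeta$, provided that we use the linearization in which $x_3$ and $x_4$ carry the characters of $s\zeta$ and $t\zeta$. Explicitly, the involution that we use throughout, and whose group is denoted by $G$, is
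\[
\iota:(x_0:x_1:x_2:x_3:x_4)\longmapsto(-x_0:-x_1:x_2:x_3:-x_4).
\]

Let $M$ be the plane $x_1=0$ in the fiber $\theta=0$. Put $W=x_2-x_1$, and let $V_+$ be the smooth quadric
\[
\lambda(1+\eps)(x_0x_3+Wx_1)=\eps(W^2+\beta x_0W+\alpha x_0^2)
\]
in the fiber $\theta=1$. Let $V_-=\iota(V_+)$. We define
\[
Y=S\cup M\cup V_+\cup V_-\subset\widetilde\P,\qquad X_0=P\cup\rho(Y)\subset\P^4 .
\]

\begin{proposition}\label{Y}
Each of $M,V_+,V_-$ contains the four rulings in its fiber. The surface $Y$ is smooth away from these twelve lines. It has normal crossings along them, except at twelve $R_3$-points. These are the six intersection points of the lines in $M$, and the three points where $L_{\pm1}$ meets the other rulings in $V_\pm$. Only $\tilde o=L_0\cap L_\infty$ lies on $E$.
\end{proposition}

\begin{proof}
For $t(u)\ne0$, the line $L_u$ is given in its fiber by
\[
x_1=\theta(x_2-ux_0),\qquad x_4+ux_2=\varphi(u)x_0 .
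\]
The four equations of two rulings $L_u,L_{u'}$ in one fiber have determinant $\pm\theta(u-u')^2$. To make the second equation regular, we multiply it by $p$ near $u=\pm1$ and by $u^{-2}$ near $u=\infty$. The determinant then vanishes exactly when $\theta=0$ or one of $u,u'$ is $\pm1$. It does so to first order in $\theta$, so the two sheets of $S$ meet transversally. Taking $u'$ infinitely near to $u$ shows that $S$ is also immersed where $s/t$ ramifies. For $t(u)=0$, the same argument applies to the equations $x_2=ux_0$ and $x_3+ux_1=sx_0/(\lambda p)$.

The lines in $M$ are $x_0=0$ and $x_4+ux_2=\varphi(u)x_0$ for $u=0,\pm r$. By Lemma~\ref{param}(d), no three are concurrent, and only $L_0\cap L_\infty$ lies on $x_4=0$.

At a root $u$ of $f$, the identities (\ref{ident}) give
\begin{equation}\label{onf}
s=u(u+1)n,\qquad s/p=\eps(u^2+\beta u+\alpha)/(1+\eps).
\end{equation}
The line $L_u$ is $W=ux_0$, $x_3+ux_1=sx_0/(\lambda p)$, and so it lies on $V_+$. So does $L_1=\{x_0=W=0\}$. These two lines meet off $E$, because $u\ne0$.
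\end{proof}

The curve $\widetilde\Gamma=Y\cap E$ has four smooth rational components $B,\ell,C_+,C_-$, lying on $S,M,V_+,V_-$ respectively. It has ten nodes and the spatial triple point $\tilde o$. Let $\Gamma\subset P$ be its image. We use the same letters for the components of $\Gamma$.

\begin{proposition}\label{gamma}
The curve $\Gamma$ is reduced of degree $9$. The map $\widetilde\Gamma\to\Gamma$ is an isomorphism except over the following points.
\begin{itemize}
\item[\rm(i)] Eight ordinary nodes, whose branches have different values of $\theta$. They are two nodes of $B$ and two points of $C_+\cap C_-$ on the line $x_2=0$, one point of each of $\ell\cap C_\pm$ off this line, and $\gamma(\pm r')$.
\item[\rm(ii)] The points $\gamma(\pm r)$. Here $C_\pm$ passes through a transversal crossing of $B$ and $\ell$, transversally to both.
\item[\rm(iii)] The points $\gamma(\pm1)$. Here $C_\mp$ passes through a transversal crossing of $B$ and $C_\pm$, and has contact of order exactly $2$ with $B$.
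\item[\rm(iv)] The ordinary triple point $o=\gamma(0)=\gamma(\infty)=(0:0:1)$.
\end{itemize}
\end{proposition}

\begin{proof}
On $B$, the ratio $x_1/x_0$ is a nonconstant M\"obius function of $u^2$. Hence $\gamma$ identifies only $0$ with $\infty$, and $u$ with $-u$ when $q(u)=0$. So the image is a rational quartic with three double points, which must be ordinary nodes. The line $\ell=\{x_1=0\}$ cuts out the reduced divisor $s=0$ on it.

When $E_1=0$, the conics $C_\pm$ are
\[
x_2^2-x_1^2+\beta x_0(\pm x_2-x_1)+\alpha x_0^2=0 .
\]
They meet on $x_0x_2=0$. By Lemma~\ref{param}(a), they are smooth and transversal to each other and to $\ell$, and the three curves have no common point. By (\ref{ident}), the equation of $C_+$ pulls back under $\gamma$ to
\[
p\bigl[f(un+e)+\lambda u(u-1)(u+\beta)f+\lambda u^2(u+1)\bigl((1+\lambda)un+(1+\lambda/\eps)e\bigr)\bigr].
\]
Since $E_1=0$ gives $1+\lambda/\eps=-(1+\lambda)$, this equals $pfR$. It has a double root at $-1$, and its other roots are simple. No node of $B$ lies on $C_+$, since $f(u),f(-u)$ are coprime and $q$ does not vanish at $\pm1,r,r'$. The list now follows from Lemma~\ref{param}(b) and (c).
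\end{proof}

Near a point of $\Gamma$, choose local equations $\zeta,\eta$ of $P$ such that $\vartheta=\eta/\zeta$ is a coordinate on $\P^1$ that is finite at the points of $\widetilde\Gamma$ above it. Then $Y$ is defined by the minors of
\begin{equation}\label{Ymatrix}
\begin{pmatrix}\vartheta-h_1&0&v_1\\0&\vartheta-h_2&v_2\end{pmatrix},
\end{equation}
where $h_i,v_i$ are functions of $\zeta$ and two coordinates on $P$. Indeed, away from $\tilde o$ these three variables embed $Y$ locally as a hypersurface. The cases are as follows.
\begin{itemize}
\item In types (i)--(iii) we have $h_1(0)\ne h_2(0)$. In types (ii) and (iii) we take $v_1=xy$, where $x,y,\zeta$ are coordinates.
\item At points not in the list we take $v_2=1$ and a constant $h_2\ne h_1(0)$.
\item At $o$ we take $\zeta=x_4/x_2$, $\eta=x_3/x_2$ and $y=x_1/x_2$. The $v_i$ define the two sheets of $S$. On them, $\theta/y$ takes the values $1$ and $1+\lambda$ at $\tilde o$. So $h_1-h_2$ is a unit times $y$.
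\end{itemize}
Put $\eta_i=\eta-\zeta h_i$. The minors of (\ref{matrix}) then define a generically reduced Cohen--Macaulay scheme with the support of $X_0$, so they define $X_0$. This description depends holomorphically on $\alpha,\beta,\eps,\lambda$. Thus the surfaces $X_0$ form a flat family over a whole neighborhood in the parameter space.

\begin{lemma}\label{invariants}
The surface $X_0$ has degree $14$, sectional genus $17$ and $\chi(\cO_{X_0})=1$.
\end{lemma}

\begin{proof}
The degree is $1+8+1+2+2$. A general hyperplane section has five rational components and $9+12$ nodes. Proposition~\ref{Y} gives $\chi(\cO_Y)=\chi(\cO_{\widetilde\Gamma})=4-12$, so $\chi(\cO_Y(-E))=0$. Since $\rho_*\cO_Y$ is locally generated by $1$ and $\vartheta$, the ideal of $P$ in $X_0$ is $\rho_*\cO_Y(-E)$.
\end{proof}

\subsection{First order deformations}

Let $N$ be the normal sheaf of $X_0$. Let $N_1\subset N$ consist of the sections that do not smooth any component of $\Gamma$ at its general point. Let $N_0\subset N_1$ consist of those that do not smooth the twelve lines either. We put $T=N/N_1$.

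By Section~\ref{sec:gen}, $T^1_Y$ is a direct sum of line bundles on the twelve lines. Their degrees are
\begin{equation}\label{degrees}
-2\ \text{ on } L_0,L_\infty,L_{\pm r},\qquad -3\ \text{ on } L_{\pm1},\qquad -1\ \text{ on the other six}.
\end{equation}
Let $N'_Y$ be the kernel of $N_Y\to T^1_Y$.

\begin{lemma}\label{sheaves}
\begin{itemize}
\item[\rm(a)] We have $N_1/N_0=\rho_*T^1_Y$, and there is an exact sequence $0\to\rho_*N'_Y\to N_0\to N_P\to0$.
\item[\rm(b)] Let $\Gamma'$ be $\widetilde\Gamma$ with $\tilde o$ separated into three points $o_1,o_2,o_3$. Then $T$ is the direct image of the line bundle
\[
\omega_{\Gamma'}(o_1+o_2+o_3)^{\otimes2}\otimes\cO_P(-2)\otimes\theta^*\cO(-1).
\]
\item[\rm(c)] A section of $N$ induces a section of $T^1_Y$ on each of the twelve lines, with at most a simple pole at the point over $P$. If the section adds $\tau(a_{ij})$ to the left $2\times2$ block of (\ref{matrix}), the residue on a line in $\{\eta_1=v_1=0\}$ is a unit times $a_{12}(0)v_2(0)$. In type {\rm(iv)} it is instead a unit times $a_{12}(0)$.
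\end{itemize}
\end{lemma}

\begin{proof}
Put
\[
\Delta=(h_1-h_2)v_1v_2,\qquad \Phi=a_{12}v_2^2+(a_{11}-a_{22})v_1v_2-a_{21}v_1^2 .
\]
The restriction of $\Delta$ to $P$ is the equation of $\Gamma$. Eliminating $\eta$ from the perturbed minors gives $\zeta\Delta=\tau\Phi$, apart from the perturbation of the $v_i$. So the image of the section in $T$ is $\Phi|_\Gamma$, a local section of $\cO(9)\otimes\cO(E)=\cO(10)\otimes\theta^*\cO(-1)$.

Multiply $\Phi$ by the square of the Poincar\'e residue of $1/\Delta$, which generates $\omega_\Gamma(-6)$. Away from $o$, we obtain $a_{12}$ and $a_{21}$ times generators of the bundle in (b) at the two points of $\widetilde\Gamma$. At $o$, the functions $\Phi$ are all those that vanish twice on each of the three branches. So we obtain all quadratic differentials with at most double poles on the branches. This proves (b).

Along a line in $\{\eta_1=v_1=0\}$ the deformation is $\eta_2v_1=\tau a_{12}v_2$, where $\eta_2=\zeta(\vartheta-h_2)$. This gives (c). At $o$, the factor $v_2$ is part of the generator of $T^1_Y$.

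Perturbations with all $a_{ij}\in(\zeta,\eta)$ correspond exactly to perturbations of (\ref{Ymatrix}), by dividing the first two columns by $\zeta$. They form $\rho_*N_Y$. Modulo these, we may assume that the $a_{ij}$ are functions on $P$. Suppose that $\Phi|_\Gamma=0$. The field $\partial_\zeta$ has $\Phi=-\Delta$ on $P$, so after adding a multiple of it we have $\Phi|_P=0$. Since $v_1,v_2$ are coprime, we get $a_{12}=cv_1$, $a_{21}=c'v_2$ and $a_{11}-c'v_1=a_{22}-cv_2$. Column operations turn this perturbation into a multiple of $\partial_\eta$. Hence $N_1$ is spanned by $\rho_*N_Y$ and vector fields, and $N_1/\rho_*N_Y=N_P$. This proves (a).
\end{proof}

\begin{lemma}\label{es}
We have $(\HH^1N_0)^G=0$. Varying the four parameters and applying projectivities that commute with $G$ gives a smooth germ $\sE$ of dimension $16$ in the Hilbert scheme. Its tangent space is $(\HH^0N_0)^G$.
\end{lemma}

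\begin{proof}
The centralizer of $G$ in ${\rm PGL}_5$ has dimension $12$, and the stabilizer of $P$ in it has dimension $9$. Also $\h^0(N_P)^G=3$ and $\HH^1N_P=0$. It therefore suffices to show that $(\HH^1N'_Y)^G=0$, and that the $4+9$ evident directions form a basis of $(\HH^0N'_Y)^G$.

Restriction to $S$ gives an exact sequence
\[
0\to\sK_M\oplus\sK_{V_+}\oplus\sK_{V_-}\to N'_Y\to N_S\to0 .
\]
Here $\sK_F$ consists of the normal fields on $F$ induced by vector fields tangent to $S$. Applying $d\theta$ gives
\[
0\to N_{F/\P^3}(-\textstyle\sum L)\to\sK_F\to\mathcal I_F\to0,
\]
where the sum runs over the four lines on $F$, and $\mathcal I_F\subset\cO_F$ is the ideal of the $R_3$-points. The left term is $\cO(-3)$ on $M$ and $\cO(1,-1)$ on $V_\pm$. So $\HH^0\sK_F=0$, and $\HH^1\sK_F$ embeds in the space of functions on the $R_3$-points modulo constants. The two quadrics together contribute at most $2$ invariant dimensions. On $M$, the involution fixes two of the six points and changes the sign of $d\theta$. So $M$ also contributes at most $2$.

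The Euler sequence of $\widetilde\P$ shows that $\HH^1N_S=0$. Since $S$ is rigid, $\HH^0N_S$ comes from perturbing the forms $x_0,x_1,x_2,s,t,\zeta$ in (\ref{scroll}). The equivariant perturbations have $5+5+5+2+3+1$ coefficients. Subtracting two scalings and two automorphisms of $S$ gives $\h^0(N_S)^G=17$. Thus $\h^0(N'_Y)^G\ge13$, and equality implies $(\HH^1N'_Y)^G=0$. It remains to show that the $13$ directions span.

Take an invariant locally trivial first order deformation of $Y$. After a projectivity, $M$ is still the plane $x_1=0$ over $\theta=0$. Then $x_1$ is divisible by $s$ on $S$, and by parity we may assume that $x_1=sb$. After rescaling $u$ and applying a further projectivity, the double line $L_1$ is still given by $u=1$, $\theta=1$ and $x_0=W=0$. By parity,
\[
x_0=p\bigl(c_1ub+(c_0+c_2u^2)\zeta\bigr),\qquad x_2-tb=p\bigl((d_0+d_2u^2)b+d_1u\zeta\bigr).
\]
The other three rulings over $\theta=1$ still meet $L_1$. So the even quartic
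\[
c_1d_1u^2-(c_0+c_2u^2)(d_0+d_2u^2)
\]
vanishes at three points and at their negatives. These six points are distinct, so the quartic is zero. As $c_0,d_2$ are units, we get $d_0=c_2=0$ and $c_1d_1=c_0d_2$. Rescaling now gives the form (\ref{scroll}), with $t$ monic and $s(1)=t(1)$. Such a pair $(s,t)$ is determined by the monic cubic $f=(t-s)/(u-1)$. Finally, $\alpha,\beta,\eps$ are local coordinates on monic cubics, because $\eps=-e(1)/n(1)$, $\eps\alpha=f(0)$ and $\alpha-\beta=f'(0)$.
\end{proof}

\begin{lemma}\label{first}
\begin{itemize}
\item[\rm(a)] We have $\h^0(N)^G=17$. The space $(\HH^1N)^G$ embeds in $\HH^1(N/N_0)^G$, which has dimension at most $4$.
\item[\rm(b)] Let $\sigma\in\HH^0T$ be the image of an invariant section that is not tangent to $\sE$. It has a double zero on each branch of $B$ at $o$, and four simple zeros at smooth points of $\Gamma$. It has no other zeros.
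\item[\rm(c)] The equality $\h^0(N)^G=17$ holds at all nearby points of $\sE$ with $E_1=E_2=E_3=0$. Conversely, let $\Lambda$ be a quotient of $\cO_\sE$. If the family over $\Lambda$ has an invariant extension over $\Lambda[\tau]/(\tau^2)$ with $\sigma\ne0$ at the closed point, then $E_1,E_2,E_3$ vanish in $\Lambda$.
\end{itemize}
\end{lemma}

\begin{proof}
The following computation is valid over any such $\Lambda$. On $B$, a section of $T$ has the form
\[
\Sigma(u)\,du^2/\bigl(s(t^2-s^2)\bigr)^2,\qquad\deg\Sigma\le8 .
\]
At $o$ we can choose $\zeta,h_i,v_i$ odd and $\eta$ even. Constant perturbations $a_{ij}$ are then invariant, and they generate $T$ on each branch. So the invariant sections on $B$ are those with $\Sigma$ even. On $\ell$, the bundle $T$ is trivial with an invariant generator, so $\ell$ imposes no condition on an even $\Sigma$.

On $C_+$, the bundle is also trivial, once we trivialize $\theta^*\cO(1)$ by $s$. It is generated by the square of a section of $\omega_{C_+}(-1)$ with simple poles at the four roots $u_i$ of $t-s$. By the residue theorem, the residues are the coefficients of the linear relation among the vectors $\gamma(u_i)$. This relation is
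\[
\sum_i\frac{n(u_i)}{s(u_i)\,(t-s)'(u_i)}\,\gamma(u_i)=0 .
\]
For the coordinate $x_1$ it holds because $\deg n=2$. For $x_0$ and $W$ it reduces, by (\ref{onf}), to $\sum1/f'=\sum u/f'=0$ over the roots of $f$.

Comparing leading coefficients at the $u_i$, we see that $\Sigma$ extends over $C_+$ exactly when it is congruent to a constant multiple of $sn^2$ modulo $t-s$. For even $\Sigma$ this means
\[
\Sigma=c_1tn^2+c_2(t^2-s^2).
\]
Thus $\h^0(T)^G=2$. The components carry $5+1+1$ invariant sections and have no $\HH^1$, and there are five orbits of nodes. Hence $(\HH^1T)^G=0$.

By (\ref{degrees}) and Lemma~\ref{sheaves}(c), such a section lifts to $N/N_0$ exactly when the residues on $L_0,L_\infty,L_{\pm r},L_{\pm1}$ vanish. The lift is then unique. The line $L_\infty$ gives $c_1+c_2=0$, so $\Sigma$ is a multiple of $\Sigma_0$. The line $L_0$ then gives $E_3=0$. Lemma~\ref{param}(a) and (e) show that the section defined by $\Sigma_0$ has the zeros stated in (b). In particular, $a_{12}$ is a unit in types (ii) and (iii), and the remaining conditions are $v_2(0)=0$. They say that $C_+$ passes through $\gamma(-1)=(0:1:-1)$ and $\gamma(r)$, that is, $E_1=E_2=0$.

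Together with Lemma~\ref{es}, this proves (b), (c) and $\h^0(N)^G=17$. Finally, (\ref{degrees}) gives $\h^1(T^1_Y)^G\le1+1+1+2$. The connecting map from $(\HH^0T)^G$ has rank one, so $\h^1(N/N_0)^G\le4$.
\end{proof}

\subsection{Smoothing}

We first describe $\widehat\sX$ over the points of types (i)--(iii), for a perturbation in which $a_{12}$ and $a_{21}$ are units. The $a_{ij}$ may now depend on $\tau$, and we write $\eta_i',v_i'$ for the perturbed entries. In the chart where the first row is $w$ times the second, the equations are
\begin{equation}\label{chart}
\eta_1'=w\tau a_{21},\qquad \tau a_{12}=w\eta_2',\qquad v_1'=wv_2' .
\end{equation}
Put $z=\eta_2'/a_{12}$, so that $\tau=zw$, and eliminate $\eta_1'$. In type (i), this chart is regular because $dv_1$ and $dv_2$ are independent. In types (ii) and (iii), it has the form (\ref{model}) near $w=0$, with $g_0=v_2|_P$. The other chart is regular in all three types, since $dv_2\ne0$.

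\begin{proposition}\label{arc}
There is an invariant deformation $\sX$ of $X_0$ over $\C[[\tau]]$ that is not tangent to $\sE$.
\end{proposition}

\begin{proof}
Write the analytic local ring of the invariant Hilbert scheme as $A/I$, where $A=\cO_\sE\{\tau\}$ has maximal ideal $\mathfrak m$. Then $I\subset\mathfrak m^2\cap(\tau)$, and $I$ has at most four generators by Lemma~\ref{first}(a).

We claim that the quadratic parts of $I$ span a space of dimension at most $3$. Lemma~\ref{sheaves}(c) gives a map from $N/N_0$ to the sheaf $\cO_{L_1}(-2)$ of sections of $T^1_Y|_{L_1}$ with a simple pole. It induces a nonzero functional
\[
\HH^1(N/N_0)^G\to\HH^1\cO_{L_1}(-2)=\C .
\]
Take an invariant first order deformation with $\sigma\ne0$. It does not smooth $L_1$. Each local extension to second order therefore gives a local section of $T^1_Y|_{L_1}$, namely the coefficient of $\tau^2$. At $\gamma(1)$ this section is $\mu_2(z)/z^2$. It has at most a simple pole, by Lemma~\ref{morse} and the tangency in Proposition~\ref{gamma}(iii). The obstruction cocycle maps to the differences of these local sections of $\cO_{L_1}(-2)$. So the functional vanishes on it, and the claim follows.

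Write $I=\tau I'$. By Lemma~\ref{first}(c), we have $I'+(\tau)=(\tau,E_1,E_2,E_3)$. Choose $g_i\in I'$ congruent to $E_i$ modulo $\tau$, for $i=1,2,3$. Since these are independent modulo $\mathfrak m^2$, we can write
\[
I'=(g_1,g_2,g_3,\tau g_4).
\]
The claim shows that $g_4$ is not a unit.

Let $\bar g_4$ be its image in $\cO'=\cO_\sE/(E_1,E_2,E_3)$, and put $\Lambda=\cO'/(\bar g_4)$. We have a family over $\Lambda[\tau]/(\tau^3)$. Along $L_1$, its coefficients of $\tau$ and $\tau^2$ are successively sections of $\cO(-3)$ with poles of order at most $1$ and $2$. Both therefore vanish, and $\mu_2(0)=0$ in $\Lambda$. By Lemma~\ref{morse}, $C_-$ is tangent to $B$ at $\gamma(1)$ over $\Lambda$. Equivalently, $pfR$ has a double root at $-1$, so $E_4\in(\bar g_4)$.

As $E_4$ is a coordinate in $\cO'$, it follows that $\bar g_4$ is a unit times $E_4$. Hence $g_1=\dots=g_4=0$ defines a smooth germ in the Hilbert scheme on which $\tau$ is a coordinate.
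\end{proof}

\begin{proposition}\label{smooth}
The generic fiber of $\sX$ is smooth.
\end{proposition}

\begin{proof}
We check this in the completed local ring at each point of $X_0$. At a point of $\Gamma$ not listed in Proposition~\ref{gamma}, the family is a hypersurface $\zeta v_1=\tau a$. By Lemma~\ref{first}(b), either $a$ is a unit, or the point is a normal crossing and $a$ has a simple zero along $\Gamma$. In both cases the generic fiber is smooth. Points of type (i) were treated above.

\vspace{1mm}
\emph{The point $o$.} We use (\ref{chart}), writing $x$ in place of $w$. Eliminating $\eta$ gives
\[
(\text{unit})\cdot\zeta xy=\tau\bigl(a_{12}+(a_{11}-a_{22})x-a_{21}x^2\bigr)
\]
on the smooth variety $v_1'=xv_2'$. By Lemma~\ref{first}(b), $a_{12}$ and $a_{21}$ vanish at $o$, while $a_{11}-a_{22}$ is a unit. So $\widehat\sX$ is regular where $x\ne0,\infty$.

Near $x=0$, the functions $x,y,z=\zeta,\tau$ are coordinates, and the equation is $zxy=\tau g$. The curve $g=0$ in the $(x,y)$-plane is smooth. It has contact of order exactly $2$ with $x=0$, because $\sigma$ has a double zero on $B$. Blow up the ideal $(z,\tau)$. In the chart $z=\tau z'$ we get $z'xy=g$, which is smooth over the base along $x=y=\tau=0$. In the chart $\tau=zw$ we get (\ref{model}). The point $x=\infty$ is symmetric.

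\vspace{1mm}
\emph{The leading sections.} On the six lines of degree $-1$ in (\ref{degrees}), the first order section has a simple pole, and hence no zero. On each of the other six lines we have the model (\ref{model}). By Lemma~\ref{morse}, $\mu(0,w)$ has order $k=2$ for $L_{\pm r}$, and order $k=3$ for $L_{\pm1},L_0,L_\infty$.

The leading section $\mu_j/z^j$ has $j\le k$. Its only pole is at $z=0$, and this pole has order less than $j$ if $j<k$. By (\ref{degrees}), the pole must have order at least $2$, and at least $3$ on $L_{\pm1}$. This forces $j=k$ in every case. So $\mu$ is a unit times $w^k$, and (\ref{model}) is regular where $\tau\ne0$.

It also follows that the leading sections on $L_{\pm r}$ and $L_{\pm1}$ have no zeros. On each of $L_0$ and $L_\infty$ there is one simple zero, which is not at $\tilde o$. This zero is fixed by $G$, whereas $G$ exchanges the other two $R_3$-points on the line. So it lies at a normal crossing point. By Section~\ref{sec:gen}, the generic fiber is smooth along all twelve lines away from $P$.

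\vspace{1mm}
\emph{Comparison of $\sX$ and $\widehat\sX$.} It remains to show that the perturbed matrix has no zero on the generic fiber. In types (i)--(iii) this holds because $a_{12}$ is a unit.

Suppose that there is a zero over $\C((\tau^{1/m}))$ that specializes to $o$. There $\eta_1'=\eta_2'$ gives $\zeta y=(\text{unit})\cdot\tau$. So $z=\zeta$ and $w=\tau/z$ both have positive order. The whole $\P^1$ over this point lies in $\widehat\sX$. Hence, for these values of $z$ and $w$, the series $xy-wg$ is divisible by $y-y_0$, where $y_0$ is the value of $y$ at the point. But this series is equivalent to $xy-\mu$ with $\mu\ne0$, which is irreducible. This is a contradiction.
\end{proof}

\subsection{Rationality}

\begin{proposition}\label{kodaira}
All plurigenera of the generic fiber of $\sX$ vanish.
\end{proposition}

\begin{proof}
Suppose that $\Psi$ is a nonzero $k$-canonical form on the generic fiber. For each component $F$ of $X_0$, multiply $\Psi$ by the power of $\tau$ that makes its restriction to $F$ a nonzero rational $k$-canonical form $\Psi_F$. Let $k\,\nu(F,L)$ be the order of its pole along a curve $L$, counted negatively for a zero.

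Poles occur only along double curves. If we blow up an $R_3$-point with middle component $F$, no pole appears on the exceptional curve, because $\widehat\sX$ is smooth over the base at its general point.

At a general point of a component $L=P\cap F$ of $\Gamma$, the family is $xy=\tau$. Write $\Psi=x^ay^bg\cdot(x^{-1}dx\wedge dz)^k$, with $g$ regular and prime to $xy$. Restriction to the two branches gives
\begin{equation}\label{ineq}
\nu(P,L)+\nu(F,L)\le2 .
\end{equation}

A general ruling of $S$ has canonical degree $-2$. It meets $B$ once and meets no other double curve. So $\nu(S,B)\ge2$, and $\nu(P,B)\le0$ by (\ref{ineq}).

Next blow up the three $R_3$-points on $V_\pm$. Let $D$ be the proper transform of $L_{\pm1}$ plus three general lines of the other ruling. It is nef, and it has degree $0$ on the proper transforms of the four double lines. Moreover $K\cdot D=-5$ and $C_\pm\cdot D=4$. So $\nu(V_\pm,C_\pm)\ge5/4$, and $\nu(P,C_\pm)\le3/4$.

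Finally, blow up $P$ at the four points of type (i) that lie in $C_+\cap C_-$ or in $\ell\cap C_\pm$. They are $R_3$-points with middle component $P$, and no three of them are collinear. The class $Q$ of the conics through them is nef. With proper transforms understood,
\[
K\cdot Q=-2,\qquad \ell\cdot Q=0,\qquad C_\pm\cdot Q=1,\qquad B\cdot Q=8 .
\]
Intersecting the divisor of $\Psi_P$ with $Q$ gives
\[
0\le-2+\nu(P,C_+)+\nu(P,C_-)+8\nu(P,B)\le-\tfrac12,
\]
which is absurd.
\end{proof}

\begin{theorem}\label{main}
There is a smooth rational surface in $\P^4$ over $\C$ with degree $d=14$, sectional genus $\pi=17$ and $K^2=-11$.
\end{theorem}

\begin{proof}
Let $X$ be the geometric generic fiber of the family in Proposition~\ref{arc}. Its ground field is an algebraic closure of $\C((\tau))$, and so it is isomorphic to $\C$. By Lemma~\ref{invariants} and Proposition~\ref{smooth}, $X$ is a smooth surface with $d=14$, $\pi=17$ and $\chi(\cO_X)=1$. It is connected, as is every surface in $\P^4$. By Proposition~\ref{kodaira}, its plurigenera vanish, and hence so does its irregularity. Castelnuovo's criterion shows that $X$ is rational. The double point formula $d^2-10d-5HK-2K^2+12\chi=0$, with $HK=18$, gives $K^2=-11$.
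\end{proof}

\begin{remark}\label{last}
A smooth rational surface $X\subset\P^4$ has $\chi(N_X)=5\pi-d^2+10d-3$. This is $26$ for our surface. If $d\ge9$, then $X$ lies on no cubic (see \cite[Proposition~2]{ellia}). If moreover $\HH^1\cO_X(3)=0$, Riemann--Roch gives $6d-3\pi+4\ge35$, that is, $\pi\le2d-11$. For $d\ge15$ this implies $\chi(N_X)\le17$. So a rational surface of degree at least $15$ must either have $\HH^1\cO_X(3)\ne0$, or lie on a Hilbert scheme whose expected dimension is less than $\dim{\rm PGL}_5=24$. We do not know whether such surfaces exist.
\end{remark}

\section*{Appendix: proof of Lemma~\ref{param}}

We work modulo $53$, at the point
\[
(\alpha,\beta,\eps,\lambda,r)=(25,2,17,4,27).
\]
Here $r^2=40$, and
\begin{align*}
n&=u^2+23, & e&=17u^2-1,\\
s&=18u^3+22u, & t&=u^4+40u^2-1,\\
f&=u^3-17u^2+23u+1, & q&=5u^4+36u^2-1,\\
R&=25(u+1)(u-27)(u-19), & \Sigma_0&=u^2(12u^4+25u^2+1).
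\end{align*}
The five polynomials $E_1$, $R(-1)$, $n(r)+e(r)$, $R(r)$, $E_3$ vanish at this point. Their Jacobian matrix with respect to $(\alpha,\beta,\eps,\lambda,r)$ is
\[
\begin{pmatrix}
0&0&6&18&0\\
35&26&29&2&0\\
37&43&15&0&18\\
10&16&15&16&35\\
10&7&25&0&0
\end{pmatrix}.
\]
Add the third row to the fourth, and subtract three times the third column from the fourth column. The determinant is then
\[
\pm18\cdot6\cdot\det\begin{pmatrix}-18&26&21\\-6&6&-21\\10&7&-22\end{pmatrix}=\mp18\cdot6\cdot15\ne0 .
\]
By Hensel's lemma, the point lifts to a simple solution over $\mathbb Z_{53}$. Its coordinates are algebraic numbers, and we embed them in $\C$. The inequalities in the lemma can be checked modulo $53$, where $r'=19$.
\begin{itemize}
\item[(a)] We have $\beta^2+4\alpha=51$, $\beta^2-4\alpha=10$ and $n(1)=24$. At the roots of $n$ we have $e=32$. The other conditions are visible above.
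\item[(b)] The discriminant of $f$ is $41$. Also $f(1)=8$, $f(-1)=13$, $f(19)=47$ and $(r-1)f(r)=t(r)=19$.
\item[(c)] As a quadratic in $u^2$, the polynomial $q$ has discriminant $44$. Also $q(r)=5$, $q(r')=33$ and $s(r')=19$.
\item[(d)] We have $\varphi(r)=16$ and $\varphi(0)=40$.
\item[(e)] In characteristic zero, $\Sigma_0$ is even of degree at most $6$, and it is divisible by $u^2$ because $E_3=0$. The quadratic $12w^2+25w+1$ has discriminant $47$. It takes the values $1,8,50$ at $w=0,r^2,r'^2$. Its sum with $5w^2+36w-1$ is $17w(w-12)$, and the latter quadratic takes the value $38$ at $w=12$. So the two quadratics have no common root. \qed
\end{itemize}

\noindent\emph{Correction to the sentence introducing $G$ in Section 3.1.} The coordinates that change sign are $x_0,x_1,x_4$, not $x_0,x_1,x_3$. The displayed formula for $\iota$ is the correct one, and $G=\langle\iota\rangle$ throughout.

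\end{document}
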